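\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\O{\mathcal O}
\def\N{\mathcal N}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\L{\mathcal L}
\def\U{\mathcal U}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\kk{\Bbbk}
\def\g{\mathfrak g}
\def\p{\check{\mathfrak p}}
\def\cG{\check G}
\def\cP{\check P}
\def\cM{\check M}
\def\sE{\mathsf E}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Eis}{Eis}
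\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Integral geometric Langlands for $GL_n$]{Integral geometric Langlands for $GL_n$ via the Drinfeld-Laumon construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective complex curve of genus $g\ge 2$ and let $\kk$ be the ring of integers or a field of any characteristic. We show that sheaves of $\kk$-modules with nilpotent singular support on the stack of rank $n$ vector bundles on $C$ are equivalent to ind-coherent sheaves with nilpotent singular support on the stack of rank $n$ local systems over $\kk$. This is the Betti geometric Langlands equivalence for $GL_n$ with integral and modular coefficients, with no restriction on $n$ or on the characteristic.
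\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective complex curve of genus $g\ge2$, and let $\kk$ be $\Z$ or a field. Consider the category $\N$ of complexes of sheaves of $\kk$-modules on $\Bun_n$, in the classical topology, whose singular support lies in the global nilpotent cone. Consider also the derived stack $\Loc$ of rank $n$ local systems on $C$ over $\kk$. Sheaves on $\Loc$ act on $\N$ through the Hecke functors. The first Whittaker coefficient is corepresented by an object $W\in\N$, and the action on $W$ has a right adjoint $\Psi$, the Whittaker functor. The sheaf $\Psi F$ on $\Loc$ records all Whittaker coefficients of $F$. The Drinfeld-Laumon construction \cite{La} goes the other way: it starts from Whittaker coefficients and tries to rebuild $F$ by a chain of Fourier transforms.

Dobrovolska \cite{Do} applied this construction to the summands of the Springer-Laumon sheaf of a trivial local system. She found that a Young diagram with widely spaced rows produces an IC sheaf of a Harder-Narasimhan stratum. The general question behind this computation is what corresponds on $\Bun_n$ to sheaves on the singular locus of reducible local systems. With coefficients of characteristic zero the answer is the geometric Langlands equivalence, in the Betti form conjectured by Ben-Zvi and Nadler \cite{BN} and proved in \cite{GLC}. That proof uses D-modules and Kac-Moody algebras, so it says nothing about torsion. We show that the same answer holds over $\Z$ and at every prime.

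Let $\Coh_{\Nilp}(\Loc)$ be the category of bounded coherent complexes with nilpotent singular support in the sense of Arinkin and Gaitsgory \cite{AG}; the definition is recalled in Section \ref{background}. We prove

\begin{theorem}[Main Theorem]\label{main}
Let $g\ge2$ and $n\geq 1$, and let $\kk$ be $\Z$ or a field. The Whittaker functor $\Psi$ is an equivalence from the category of compact objects of $\N$ onto $\Coh_{\Nilp}(\Loc)$. Consequently there is an equivalence
$$\mathrm{Shv}_{\Nilp}(\Bun_n,\kk)\simeq \Ind\Coh_{\Nilp}(\Loc)$$
which commutes with the Hecke functors and sends $W$ to the structure sheaf.
\end{theorem}

Along the way we identify Eisenstein series of Whittaker sheaves with direct images from stacks of parabolic local systems, over $\Z$ (Theorem \ref{eis}). These are the objects that account for nonzero singular support on $\Loc$.

\subsection*{The theorem of \cite{GLC} as the characteristic zero case of the Main Theorem}

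For $\kk=\Q$ the Main Theorem is the case $G=GL_n$, $g\geq 2$, of \cite{GLC}. We do not reprove that case. It is used in Section \ref{endomorphisms}, together with the existence of $\ell$-adic eigensheaves. In positive characteristic, Gaitsgory \cite{Ga2} constructed eigensheaves for irreducible local systems, Nadler and Yun \cite{NY} attached Langlands parameters to nilpotent sheaves, and the local Casselman-Shalika equivalence was proved in \cite{BGMRR} and, for Betti sheaves, in \cite{Sa}. The Main Theorem is a global analogue of the integral conjecture of Fargues and Scholze \cite{FS}.

The proof has two new steps. The first is an estimate: on sheaves with support of finite type, the terms lost at each Fourier transform move to arbitrarily high cohomological degree as the section used in the construction becomes more negative. This gives full faithfulness. The second is the computation of $\Psi$ on Eisenstein series from two extreme Harder-Narasimhan strata, without Zastava spaces. The degrees $\mu_i+(i-1)(2g-2)$ of these strata are those found in \cite{Do}.

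Several other ingredients adapt known ideas. We use the Fourier transforms in the form of \cite{Ga1}. Exactness of Hecke functors modulo degenerate sheaves goes back to \cite{Ga1} and \cite{FR}. In characteristic zero Corollary \ref{orth} is dual to a theorem of Beraldo \cite{Be}, and Theorem \ref{eis} is a case of the compatibility with Eisenstein series in \cite{GLC}; see also \cite{Ta}. Proposition \ref{kernel} uses the Drinfeld-Pl\"ucker formalism of \cite{AB}, and the arguments with weights are modelled on \cite{HL}.

\subsection*{Organization of the paper}

In Section 2 we recall nilpotent sheaves, local systems, Hecke functors and the Drinfeld-Laumon construction.
In Section 3 we study the action of the Hecke functors on Whittaker sheaves.
In Section 4 we bound the degenerate terms of the construction.
In Section 5 we compute the endomorphisms of $W$ and deduce full faithfulness.
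In Section 6 we restrict Hecke translates of $W$ to Harder-Narasimhan strata.
In Section 7 we apply $\Psi$ to Eisenstein series.
Finally, in Section 8 we prove the Main Theorem by induction on the Levi subgroup.

\section{Background}\label{background}

We write $\Hom$ for the derived Hom complex and $\Hom^i$ for its cohomology. An object is \emph{built from} some others if it lies in the thick subcategory they generate. Fix $x\in C$. Let $\Omega$ be the canonical bundle and put $\gamma=2g-2$. The dual group is $\cG=GL_n$ over $\kk$, with Lie algebra $\g$. Representations are finite free $\kk$-modules unless we say otherwise. A \emph{tilting} module is a summand of a sum of tensor products of exterior powers of the standard representation and of $\det^{-1}$. Tilting modules have good filtrations, and every representation is built from them \cite{Ja}.

\subsection*{Nilpotent Sheaves}

Objects of $\N$ are weakly constructible, with no finiteness condition on stalks. We use the perverse t-structure unless we say otherwise; \emph{connective} means lying in degrees $\le0$. The nilpotent cone is Lagrangian, and microstalks at its smooth points are t-exact and detect its components in the singular support \cite{KS}. On an open substack $\U$ of finite type, the objects corepresenting one microstalk for each component add up to a compact projective generator of $\N(\U)$. A sheaf has \emph{finite type support} if its stalks vanish outside such a $\U$. We use four known results.

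\begin{itemize}
\item[(N1)] Let $\Bun_n^{\le\theta}$ be the open substack where the Harder-Narasimhan polygon is at most $\theta$. If all gaps $\theta_i-\theta_{i+1}$ are large, then $!$-extension and $*$-extension from it preserve nilpotence \cite[Theorem 19.1.3]{AGKRRV}. We call these open substacks, and finite disjoint unions of them, \emph{admissible}. In particular $\N$ is generated by compact objects with finite type support.
\item[(N2)] Hecke functors preserve $\N$, and on $\N$ they are locally constant in the point of $C$ \cite[Theorem 1.2.1]{NY}.
\item[(N3)] Consider the stack of bundles with a full flag whose subquotients, starting from the subbundle, are $\Omega^{n-1},\dots,\Omega,\O$. Let $f$ be the sum of the $n-1$ extension classes in $H^1(\Omega)$. Let $\coeff$ be the $!$-pullback to this stack followed by the stalk of the vanishing cycles of $f$ at the split flag. Up to a shift, $\coeff$ is the microstalk on $\N$ at a regular nilpotent Higgs field \cite{NT}.
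\item[(N4)] For the maps $p:\Bun_P\to\Bun_n$ and $q:\Bun_P\to\Bun_M$, and the maps $p^-,q^-$ for the opposite parabolic, we have $q_*p^!\simeq q^-_!(p^-)^*$ \cite{DG}.
\end{itemize}

The source for (N2) allows our rings of coefficients. The sources for (N1), (N3), (N4), and for the Fourier transforms below, work over a field, usually of characteristic zero. Their proofs use base change, the contraction principle and estimates of singular support. These hold for weakly constructible sheaves over $\Z$ \cite{KS}, and we use the statements in that generality.

We normalize $\coeff$ to be t-exact, and let $W\in\N$ corepresent it. Then $W$ is compact and connective, and has finite type support.

\subsection*{Local Systems}

Let $Y=\cG^{2g}$, and let $Z$ be the derived fiber of the product of commutators $Y\to\cG$ over $1$. Then $\Loc=Z/\cG$, and $\O_Z$ is the Koszul algebra $\O_Y\otimes\bigwedge(\g^*[1])$. The commutators land in $SL_n$. Let $Z'$ be the derived fiber of $Y\to SL_n$ and let $\O'$ be its structure sheaf. Then
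$$\O=\O'\otimes{\textstyle\bigwedge}[\epsilon],\qquad \deg\epsilon=-1.$$

\begin{lemma}\label{charvar}
Let $\kk=\Z$. Then $Z'$ is a normal scheme, flat over $\Z$, with geometrically integral fibers. For tilting $T$, the complex $R\Gamma(\Loc,T\otimes\O)$ is connective. In particular $R\Gamma(\Loc,\O')$ is the normal domain $R=\O(Z')^{\cG}$, placed in degree $0$.
\end{lemma}

\begin{proof}
The number of $\mathbb F_q$-points of $Z'$ is $(1+o(1))q^{(2g-1)n^2+1}$ \cite{LS}. So every fiber is geometrically irreducible of the expected dimension, and $Z'$ is a flat complete intersection. Each fiber is smooth at irreducible representations, hence reduced. The generic fiber is normal \cite[Theorem 11.1]{Si}, so $Z'$ is normal.

The modules $\O(Y)$ and $\Sym^j\g^*$ have good filtrations. The exact Koszul complex $\bigwedge^i\to\bigwedge^{i-1}\otimes\Sym^1\to\dots\to\Sym^i$ shows by induction that $\bigwedge^i\g^*$ has good filtration dimension at most $i$. This gives the connectivity.
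\end{proof}

Let $\kk$ be a field and let $\F$ be coherent on $\Loc$. The non-equivariant $\Ext^*_Z(\F,\F)$ is a finitely generated module over $\O(Y)\otimes\Sym(\g[-2])$. Its support is the singular support of $\F$. It consists of pairs $(y,\xi)$ with $\xi\in\g^*\simeq\g$ commuting with $y$, and it is called nilpotent if every such $\xi$ is nilpotent. Over $\Z$ we impose this condition on $\F\otimes\Q$ and on all $\F\otimes\mathbb F_\ell$.

\subsection*{Hecke Functors}

We normalize the Satake equivalence \cite{MV} so that the standard representation raises the degree of a bundle by one. Let $\D$ be the category of $\O_Z$-modules in $\Ind\Perf(B\cG)$. It is compactly generated by the $T\otimes\O$ with $T$ tilting. Every object has an underlying quasi-coherent complex on $\Loc$. The right adjoint of this forgetful functor embeds bounded below quasi-coherent complexes fully faithfully in $\D$.

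By (N2), the factorization homology $\int_C\Ind\Perf(B\cG)$ acts on $\N$ (\cite[Remark 1.3.3]{NY}, \cite[\S X.3]{FS}). This category is $\D$. Indeed, $\Ind\Perf(B\cG)$ is the category of $\O(\cG)$-modules in $\Ind\Perf(B\cG^2)$, so the usual cell structure on $C$ yields modules over $\O(\cG^{2g})\otimes_{\O(\cG)}\kk=\O_Z$. We write $*$ for the action, and $V*F$ for $(V\otimes\O)*F$, which is the Hecke functor at $x$.

Put $\Phi(\F)=\F*W$, and let $\Psi$ be its right adjoint. It is continuous and $\D$-linear, and
$$\Hom(V\otimes\O,\Psi F)=\Hom(V*W,F)=\coeff(V^**F).$$
All of this is compatible with extension of scalars from $\Z$ to a field.

\subsection*{The Drinfeld-Laumon Construction}

To have an exponential local system $\exp$ we use wild Betti sheaves \cite{Sc}. They contain ordinary sheaves fully faithfully, compatibly with the six operations, and they have a Fourier transform. We suppress the extension of coefficients from the notation. For $F\in\N$, the direct image along $f$ in (N3) is monodromic, so integration against $\exp(f)$ computes $\coeff(F)$.

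Fix a component of $\Bun_n$ and a line bundle $\L$, and put $\L_i=\L\otimes\Omega^{1-i}$. Let $Q_k$ be the stack of bundles $E$ with nonzero maps $\kappa_i:\L_1\otimes\dots\otimes\L_i\to\bigwedge^iE$, for $i\le k$, which satisfy the Pl\"ucker relations. Write $\pi:Q_1\to\Bun_n$ and $\rho_k:Q_k\to Q_1$ for the projections. We recall the following from \cite[\S\S4--5]{Ga1}.

There are Whittaker categories $\Wh_k$ of sheaves on $Q_k$, and $\Wh_1$ consists of all sheaves. The Fourier transform identifies $\Wh_k$ with the Whittaker category of the stack where $\kappa_{k+1}$ is present but may vanish. The inverse is both the $!$- and the $*$-direct image. Restriction to $\kappa_{k+1}\neq0$ gives a functor $\Wh_k\to\Wh_{k+1}$. The composite $w_k:\Wh_1\to\Wh_k$ is right adjoint to $\rho_{k!}$ and left adjoint to $\rho_{k*}$. We put $w=w_n$.

Objects supported on $\kappa_{k+1}=0$ are called \emph{degenerate}. Stratify $Q_k$ by the degree $m$ of the rank $k$ subbundle $E'\subset E$ defined by $\kappa_k$. On each stratum, pullback identifies degenerate objects with the last Whittaker category for $E'$, with $E/E'$ as a parameter. Finally, objects of $\Wh_n$ are supported on the finite type locus where the flag has subquotients $\L_i(D_i)$ with $0\le D_1\le\dots\le D_n$.

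\section{Action of the Hecke functors}

We show that the Whittaker functor determines the result of the Fourier transforms, and that it is exact.

\subsection{Hecke Functors on Whittaker Sheaves}

Take $\L=\Omega^{n-1}$. For a finite set $I$, let $\Wh(I)$ be the Whittaker category in which the $\kappa_i$ may have poles at $x$ and at points indexed by $I$, while $\kappa_n$ is invertible elsewhere \cite{FGV1}. We take its objects to be constructible along the diagonal stratification of $C^I\times\{x\}$. In $\Wh(\emptyset)$, each dominant weight $\mu$ gives the stratum where the flag has subquotients
\begin{equation}\label{flag}
\Omega^{n-1}(\mu_nx),\ \dots,\ \Omega(\mu_2x),\ \O(\mu_1x).
\end{equation}
Let $\Delta_\mu$ and $\nabla_\mu$ be the $!$- and $*$-extensions of $\exp(f)$ from this stratum, in the perverse normalization. Write $\star$ for convolution.

\begin{lemma}\label{cs}
The functor $V\mapsto V\star\Delta_0$ is an equivalence $\Ind\Perf(B\cG)\simeq\Wh(\emptyset)$. If all weights of $V$ are $\le\lambda$, then $V\star\Delta_0$ is built from the $\Delta_\mu$ with $\mu\le\lambda$. If $V$ is a tensor product of exterior powers and powers of $\det$ with highest weight $\lambda$, then $\Delta_\lambda$ occurs once.
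\end{lemma}

\begin{proof}
We follow the idea of \cite{BGMRR}. We have $\Delta_0=\nabla_0$, and $\Hom(\Delta_\mu,\nabla_\nu)$ is $\kk$ for $\mu=\nu$ and zero otherwise. The stalk of $\bigwedge^i\star\Delta_\mu$ on a dominant stratum $\mu+\nu$ is the compactly supported cohomology of a Schubert cell on which the character is trivial \cite[\S7]{FGV1}. So $\bigwedge^i\star\Delta_\mu$ is filtered by the $\Delta_{\mu+\nu}$, where $\nu$ is a weight of $\bigwedge^i$ and $\mu+\nu$ is dominant. The same holds for $\nabla$. This is the Pieri rule. It gives the last two assertions, and shows that the image generates. It also shows that for tilting $T$ the complex $\Hom(\Delta_0,T\star\Delta_0)$ is a free module in degree $0$ of the same rank as $T^{\cG}$.

It remains to check that $T^{\cG}$ injects into it over every field. Suppose that a nonzero map $\kk\to T$ is sent to zero. The coevaluation $\kk\to S\otimes S^*$ factors through this map for some nonzero tilting $S$. In characteristic zero take $S=\kk$. Otherwise take a large Steinberg module: the functions on $\cG$ modulo a maximal torus form an injective module, which is the union of the $S\otimes S^*$. Then $S\star\Delta_0=0$, contrary to the filtration.
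\end{proof}

Now let $\L=\Omega^{n-1}(-Nx)$. For fixed $T$ and large $N$, the object $T\star\Delta_0$ belongs to $\Wh_n$, and
\begin{equation}\label{types}
\Hom(T\star\Delta_0,w\pi^!F)=\Hom(T\otimes\O,\Psi F)\qquad(F\in\N).
\end{equation}

\begin{proposition}\label{factor}
Let $F,K\in\N$. A morphism $\Psi F\to\Psi K$ in $\D$ induces a morphism $w\pi^!F\to w\pi^!K$ compatible with \eqref{types}. If $\Psi F=0$, then $w\pi^!F=0$.
\end{proposition}

\begin{proof}
Let $\Rep(I)$ be the factorization category of $\Ind\Perf(B\cG)$ over $C^I\times\{x\}$. Convolution with $\Delta_0$ gives a functor $\Rep(I)\to\Wh(I)$. Satake sheaves are universally locally acyclic, so this functor commutes with $!$-restriction to the diagonal strata. On each stratum it is an equivalence by Lemma \ref{cs}. Hence it is an equivalence.

Let $c_I(F)\in\Wh(I)$ be the value on $F$ of the right adjoint to the direct image to $\Bun_n$. By the construction of the action of $\D$, the object $c_I(F)$ is the image of $\Psi F$ under the right adjoint of $\Rep(I)\to\D$. This is compatible with restriction to diagonals.

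Let $Q_{n,I}\subset Q_n\times C^I$ be the locus where every zero of $\kappa_n$ is $x$ or one of the marked points. The $!$-pullback of $w\pi^!F$ to $Q_{n,I}$ is the $!$-restriction of $c_I(F)$. The space of finite subsets of $C$ containing a given one is homologically contractible. So $!$-pullback from $Q_n$ to the system of the $Q_{n,I}$ is fully faithful. Both assertions follow.
\end{proof}

\subsection{Hecke Functors and the Perverse t-structure}

\begin{proposition}\label{exact}
For tilting $T$, the functor $\Hom(T*W,-)$ is t-exact on $\N$.
\end{proposition}

\begin{proof}
Let $\N_{\rm irr}\subset\N$ consist of the sheaves whose singular support contains no generically regular Higgs field. It is stable under truncations and subquotients, and it is killed by $\coeff$. So it suffices to show that the Hecke functor $H$ of an exterior power preserves $\N_{\rm irr}$ and is t-exact on the quotient.

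Let $(E,\theta)$ be a smooth point of the nilpotent cone with $\theta$ generically regular. By (N2) we may apply $H$ at a point $y$ where $\theta$ is regular. On a chart near $E$, choose a holomorphic function $h$ such that the graph of $dh$ meets the cone only at $(E,\theta)$, and transversally. By proper base change, the microstalk of $HF$ is the cohomology of the vanishing cycles of $h$ on the smooth pullback of $F$ to the Hecke correspondence. These are supported at points where $dh$ is a nilpotent Higgs field preserving the modification. At such a point the bundle is $E$, and the modification is given by a $\theta(y)$-stable subspace of fixed dimension. There is exactly one such subspace. So if $F$ is perverse the microstalk lies in degree $0$, and if $F\in\N_{\rm irr}$ it vanishes.
\end{proof}

\section{Full faithfulness of the DL construction up to degenerate terms}

Let $N=-\deg\L$ and $\chi=\chi(C,\L^{-1}\otimes E)$. Over a fixed substack of finite type, and for large $N$, the map $\pi$ is the complement of the zero section in a vector bundle of rank $\chi$. So a sheaf $F$ with finite type support has a natural map $\pi^*F[2\chi]\to\pi^!F$, which is an isomorphism over any fixed finite type open substack once $N$ is large.

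\begin{theorem}\label{estimate}
Let $B$ be a stack of finite type. Let $F$ and $K$ be weakly constructible sheaves with finite type support on the product of $B$ with a component of $\Bun_n$. Suppose that $F$ is bounded above and $K$ is bounded below. Then there is a constant $c$ such that, for all large $N$, the fiber of
$$\Hom(F,K)\longrightarrow\Hom(w\pi^*F[2\chi],\,w\pi^!K)$$
lies in degrees $\ge N-c$.
\end{theorem}

\begin{proof}
On finite type stacks the choice of t-structure only affects constants, so we use the standard one. We argue by induction on $n$. Put $F_1=\pi^*F[2\chi]$ and $K_1=\pi^!K$. The cone of $\pi_!F_1\to F$ lies in degrees $\le c-2\chi$. So $\Hom(F,K)\to\Hom(F_1,K_1)$ is an isomorphism in the required range. This settles the case $n=1$.

Let $1\le k<n$. The fiber of
$$\Hom(w_kF_1,w_kK_1)\to\Hom(w_{k+1}F_1,w_{k+1}K_1)$$
is the complex of maps from the $*$-restriction of one Fourier transform to $\kappa_{k+1}=0$ to the $!$-restriction of the other. Filter it by the degree $m$ of the subbundle $E'$. Let $P$ be the parabolic of type $(k,n-k)$, and on the component $\deg E'=m$ put
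$$F'=q_!p^*F[2\dim q],\qquad K'=q_*p^!K.$$
These are sheaves on $\Bun_k\times\Bun_{n-k}\times B$. Let $w',\pi',\chi'$ refer to the construction for $E'$.

We claim that the $m$-th graded piece is
\begin{equation}\label{term}
\Hom\big(w'\pi'^*F'[2\chi'],\ w'\pi'^!K'\big)[-2(\chi-\chi')].
\end{equation}
Indeed, take an object of the last Whittaker category for $E'$, pull it back to the stratum, and push it forward to $Q_1$. By base change, this is the same as pushing it forward to the stack of pairs $\L\hookrightarrow E'$, pulling back along $q$, and pushing forward along $p$. With $*$-direct images, the left adjoint of this functor sends $F_1$ to $w'\pi'^*F'[2\chi]$. With $!$-direct images, the right adjoint sends $K_1$ to $w'\pi'^!K'$. These adjoints compute the $*$- and $!$-restrictions to the stratum, which proves the claim.

Bundles in the support of $F$ have no subbundles of very large degree, so $F'=0$ for $m\gg0$. By (N4), $K'=q^-_!(p^-)^*K$, so $K'=0$ for $m\ll0$. Thus only finitely many $m$ contribute, and they do not depend on $N$. For each of them, $F'$ and $K'$ have finite type support, $F'$ is bounded above and $K'$ is bounded below. By the theorem for $GL_k$, the Hom complex in \eqref{term} is bounded below uniformly in $N$. Finally $\chi-\chi'$ equals $(n-k)N$ plus a constant.
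\end{proof}

\begin{corollary}\label{ghost}
Let $F,K\in\N$ have finite type support, with $F$ bounded above and $K$ bounded below. Let $T$ be tilting. For every $u:\Psi F\to\Psi K$ there is $u':F\to K$ such that $u$ and $\Psi u'$ induce the same map on $\Hom^*(T\otimes\O,-)$.
\end{corollary}

\begin{proof}
Work on one component and take $N$ large. By Proposition \ref{factor}, $u$ gives a map $w\pi^*F[2\chi]\to w\pi^!F\to w\pi^!K$. By Theorem \ref{estimate} it comes from some $u'$. The object $T\star\Delta_0$ is supported over a finite type substack of $\Bun_n$ which does not depend on $N$. So every map from it to a shift of $w\pi^!F$ lifts to $w\pi^*F[2\chi]$. Now use \eqref{types}.
\end{proof}

\begin{corollary}\label{orth}
Let $F,K\in\N$. If $\Psi F=0$ and $K$ has finite type support, then $\Hom(F,K)=0$.
\end{corollary}

\begin{proof}
Let $j$ be an admissible open embedding containing the support of $K$. Then $K=\lim_s j_!\tau^{\ge-s}j^*K$, so we may assume that $K$ is bounded below. By Proposition \ref{exact} we may assume that $F$ is bounded above. For admissible $\U$ let $F_\U$ be the extension by zero of $F|_\U$. Then $\Hom(F,K)=\lim_\U\Hom(F_\U,K)$.

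Fix $\U$ and $i$. Choose $N$ such that $\Hom^i(F_\U,K)$ injects into $\Hom^i(w\pi^*F_\U[2\chi],w\pi^!K)$. Choose $\U'\supset\U$ containing the image of the locus which supports $\Wh_n$. Then $w\pi^!F_{\U'}=w\pi^!F=0$ by Proposition \ref{factor}. Hence $\Hom^i(F_{\U'},K)\to\Hom^i(F_\U,K)$ is zero. So these inverse systems are pro-zero, and the limit vanishes.
\end{proof}

\section{Endomorphisms of the Whittaker sheaf}\label{endomorphisms}

Let $\kk=\Z$ and $A=\Psi W$. For $X\in\D$ put $H_T^j(X)=\Hom^j(T\otimes\O,X)$. By Proposition \ref{exact}, $H^j_T(A)=0$ for $j>0$ and $T$ tilting. We use two results in characteristic zero.

\begin{itemize}
\item[(G1)] The unit $\O\to A$ becomes an isomorphism after tensoring with $\Q$ \cite{GLC}.
\item[(G2)] Every irreducible $\overline\Q_\ell$-adic local system of rank $n$ on $C$ is the eigenvalue of a constructible $\ell$-adic Hecke eigensheaf with nilpotent singular support and nonzero first Whittaker coefficient (\cite{FGV2}, \cite{Ga1}; for the ground field $\mathbb C$ see \cite[\S2]{GR}).
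\end{itemize}

\begin{lemma}\label{retract}
The map $\O\to\O'$ extends to a map $A\to\O'$ in $\D$.
\end{lemma}

\begin{proof}
By Lemma \ref{charvar}, the objects $T\otimes\O$ are projective generators for a t-structure on $\D$. In it $A$ is connective and $\O'$ lies in the heart. So it suffices to show that the map $H^0_T(A)\to H^0_T(\O')\otimes\Q$ given by (G1) lands in $H^0_T(\O')$.

First let $T=\Z$. Let $a\in\End^0(W)$ have image $\bar a\in R\otimes\Q$. Let $\mathfrak o$ be the ring of integers of a finite extension of $\Q_\ell$, and let $\sigma\in Z'(\mathfrak o)$ have absolutely irreducible reduction. Take the eigensheaf of (G2), and a perverse cohomology sheaf of it with nonzero coefficient. Restrict this to an admissible open substack containing the support of $W$, choose a torsion-free perverse lattice, and extend by zero. Microstalks of the lattice are torsion-free, so we get an object $F\in\N$. Its coefficient is finitely generated over a ring of $\ell$-adic integers. The element $a$ acts on $\coeff(F)=\Hom(W,F)$, and rationally it acts with eigenvalue $\bar a(\sigma)$. So $\bar a(\sigma)$ is integral. Every irreducible $\overline{\mathbb F}_\ell$-point of $Z'$ is smooth, so it lifts to such a $\sigma$. The fibers of $Z'$ are integral, so $\bar a\in R$.

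For general $T$ we may assume that the center acts trivially. Let $a\in H^0_T(A)$. By the first case, $\bar a$ pairs into $R$ with every invariant section of $T\otimes\O'$. The irreducible locus of $Z'$ is a $PGL_n$-torsor over an open subset of $\Spec R$. So these sections generate $T\otimes\O'$ there, and $\bar a$ has no pole along any fiber.
\end{proof}

\begin{theorem}\label{ff}
The map $\O\to\Psi W$ is an isomorphism. For $F,K\in\N$ with $K$ of finite type support, $\Hom(F,K)=\Hom(\Psi F,\Psi K)$. Both statements hold over $\Z$ and over every field.
\end{theorem}

\begin{proof}
Put $W'=\O'*W$ and $A'=\Psi W'=A\otimes\O'$. The sheaf $W'$ is a colimit of nonnegative shifts of $W$. So it is connective and has finite type support. There are two maps $A\to A'$: the natural one $u_1$, and the composite $u_2:A\to\O'\to A'$ from Lemma \ref{retract}. They agree on the unit section.

Apply Corollary \ref{ghost} to $u_1-u_2$, with $F=W$, $K=j_!\tau^{\ge-s}j^*W'$, and the tilting module $T\oplus\Z$. The resulting $u':W\to K$ is determined by its value on the unit, so it is zero. The map $A'\to\Psi K$ is an isomorphism on $H^j_T$ for $j\ge-s$. Since $s$ is arbitrary, $u_1$ and $u_2$ agree on every $H^j_T$.

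Now use the triangle $A'[1]\to A\to A'$. In degree $0$ the map $u_1$ is bijective, so $H^0_T(\O')\to H^0_T(A')$ is surjective. It is injective by (G1), as its source is torsion-free. In degree $j<0$ we get $u_1=0$, so $H^j_T(A')$ injects into $H^{j+2}_T(A')$. But $H_T^j(A')$ is torsion by (G1), while $H^0_T(A')$ is torsion-free and $H^1_T(A')=0$. By descending induction $H^j_T(A')=0$ for all $j<0$. Thus $\O'\simeq A\otimes\O'$. Since $\O$ is built from $\O'$, we get $\O\simeq A$. This persists after extension of scalars.

It follows that $\Psi\Phi=\mathrm{id}$. So $\Psi$ kills the cone of $\Phi\Psi F\to F$, and Corollary \ref{orth} gives the second statement.
\end{proof}

\section{Support of Hecke translates on Harder-Narasimhan strata}

Let $P$ be a standard parabolic with Levi $M$ and blocks $n_1,\dots,n_r$. Put $a_j=n_1+\dots+n_j$. A point of $\Bun_P$ is a flag of subbundles of ranks $a_j$. Put $\Eis=p_!q^*[\dim q]$. By the K\"unneth formula $\N_M$ is the tensor product of the categories of the blocks, so the results above apply to $M$. We normalize $W_M$ by twisting the Whittaker data of the $j$-th block by $\Omega^{a_{j-1}}$.

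Let $\cP\subset\cG$ be the block \emph{lower} triangular subgroup, with Lie algebra $\p$, and put $d=\dim\cG/\cP$. The character $\lambda=\det(\g/\p)$ is dominant, and its exponent on the $j$-th block is $(n-a_j)-a_{j-1}$. Write $(k)$ for the twist by $\lambda^k$. Let $T_1$ be a tensor product of exterior powers and powers of $\det$ with highest weight $\lambda$, and put $T_k=T_1^{\otimes k}$. There is a surjection of $\cP$-modules $T_k(-k)\to\kk$. Its Koszul complex, and the dual complex, show the following for every $k\geq1$.

\begin{itemize}
\item[(K)] The trivial $\cP$-module is built from modules $V(-jk)$ with $j\ge1$, where $V$ is a $\cG$-module with weights $\le jk\lambda$. It is also built from their duals.
\end{itemize}

\subsection{Deep Strata}

Fix an admissible open $\U\subset\Bun_M$ in one component. Let $\eta$ be a character of $\cM$ all of whose gaps between consecutive blocks are large. Let $\U_\eta$ be the corresponding translate of $\U$. The preimage $S$ of $\U_\eta$ in $\Bun_P$ is a unipotent gerbe over $\U_\eta$, and $i:S\to\Bun_n$ is a locally closed embedding onto a union of Harder-Narasimhan strata. We call $S$ a \emph{deep stratum}. We identify sheaves on $S$ and on $\U_\eta$ by $q^*[\dim q]$. On such sheaves $\Eis=i_!$ is fully faithful and right t-exact.

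\begin{lemma}\label{deep}
The functors $i_!,i_*,i^*,i^!$ preserve nilpotence. Let $K$ be supported on $\U_{\eta^{-1}}$, and let $\res^-$ be the $*$-restriction to the deep stratum of the opposite parabolic over $\U_{\eta^{-1}}$. Then
$$\Hom(\Eis K,F)=\Hom(K,\res^-F)[-\gamma d].$$
\end{lemma}

\begin{proof}
The stratum $S$ is closed in some admissible $\Bun_n^{\le\theta}$. Its complement there is the union of the $\Bun_n^{\le\theta-\alpha}$, where $\alpha$ runs over the simple coroots outside $M$. These and their intersections are admissible. Every Higgs field on a bundle in $S$ preserves the flag. So a sheaf on $\U_\eta$ is nilpotent exactly when its direct image to $\Bun_n^{\le\theta}$ is. The first assertion now follows from (N1). The second follows from (N4), because $\dim q+\dim q^-=\gamma d$.
\end{proof}

Let $\theta\in\Z^r$ be the degree of $\U$ minus the degree of the support of $W_M$. Write $\theta\le0$ if its sum is zero and its partial sums are nonpositive.

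\begin{proposition}\label{top}
Let $k$ be large in terms of $\U$, let $S$ be the deep stratum for $\eta=\lambda^k$, and let $K$ be a nilpotent sheaf on $S$.
\begin{itemize}
\item[(a)] Suppose $\theta\not\le0$, and let $V$ be any $\cG$-module with weights $\le k\lambda$. Then $\Hom(V*W,i_!K)=0$ and $i^*(V*W)=0$.
\item[(b)] Suppose that $\theta=0$ and that $\U$ is large. Then $\Hom(T_k*W,i_!K)=\Hom(W_M(k),K)$ and $i^*(T_k*W)=W_M(k)$.
\item[(c)] The resulting map $T_k*W\to i_!W_M(k)$ has connective fiber.
\end{itemize}
\end{proposition}

\begin{proof}
On $\N$, the functor $\Hom(V*W,-)$ is corepresented by the direct image of $V\star\Delta_0$. By Lemma \ref{cs} this is supported on bundles $E$ with a flag \eqref{flag} for some dominant $\mu\le k\lambda$. The subquotients have degrees $\nu_i=\mu_i+(i-1)\gamma$.

Suppose that such an $E$ lies in the closure of $S$. Then for each $j$ it has a subbundle of rank $a_j$ whose degree is at least that occurring on $S$. The degree of a subbundle of rank $a_j$ is at most the sum of the $a_j$ largest $\nu_i$. So the polygon of $\mu$ is within a bounded distance of the polygon of $k\lambda$ at every $a_j$. It is concave and lies below that polygon, so $\mu-k\lambda$ is bounded independently of $k$. For large $k$ the $a_j$ largest $\nu_i$ are therefore the first ones. Comparing degrees gives $\theta\le0$. This proves (a), the second equality following by adjunction from $\Hom(V*W,i_*K)=0$.

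If $\theta=0$, the same comparison gives $\mu=k\lambda$ and shows that the subbundles split the flag at each $a_j$. So $E$ is a direct sum of blocks with Whittaker flags, and $E\in S$. Thus the direct image of $T_k\star\Delta_0$ is supported in an open set in which $S$ is closed. Its restriction to $S$ is the direct image of the Whittaker sheaf of $M$, twisted by $\lambda^k$. This gives (b) up to a shift. Applying the formula to $i_{!*}K$ for perverse $K$, we see from Proposition \ref{exact} that the shift is zero.

For (c), let $F\in\N$ be perverse, and let $F'\subset F$ be the image of ${}^pH^0(i_!\,{}^pH^0i^!F)$. By (b), $\Hom^0(i_!W_M(k),F)=\Hom^0(T_k*W,F')$. By exactness this injects into $\Hom^0(T_k*W,F)$. So our map of connective objects is surjective on ${}^pH^0$.
\end{proof}

\subsection{Hecke Functors and Eisenstein Series}

\begin{proposition}\label{kernel}
There is an exact $\Perf(B\cG)$-linear functor $U\mapsto\Eis_U$ from $\Perf(B\cP)$ to functors from sheaves on $\Bun_M$ to sheaves on $\Bun_n$, such that $\Eis_U(K)=\Eis(U*K)$ when $U$ is an $\cM$-module.
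\end{proposition}

\begin{proof}
Let $\mathcal K$ be the category of constructible complexes with bounded support on the affine Grassmannian $\Gr_G$, equivariant under the arc group of $M$. The reductions of a $P$-bundle to $M$ on the formal disc at $x$ form a pro-unipotent torsor. So $\mathcal A\in\mathcal K$ defines a functor $\Eis_{\mathcal A}$: pull back to $\Bun_P$, modify the bundle at $x$ with kernel $\mathcal A$, and push forward. Let $\CT$ be the constant term functor from $\Gr_G$ to $\Gr_M$, normalized as in the Satake equivalence. As in \cite[\S2]{BG}, the stratification by semi-infinite orbits filters $\Eis_{\mathcal A}$, with graded pieces $\Eis$ composed with the Hecke functors of the components of $\CT(\mathcal A)$. In particular $\Eis_{\mathcal A}=0$ if $\CT(\mathcal A)=0$.

For an $\cM$-module $U$, let $\delta(U)$ be its Satake sheaf on $\Gr_M\subset\Gr_G$, shifted so that $\CT\delta(U)=U$. For a $\cG$-module $V$, the kernel $\delta(U)\star V$ has constant term $U\otimes V$ and defines the functor $V*\Eis(U*-)$. We claim that these kernels have no negative Ext groups, that $\CT$ is injective on $\Hom^0$ between them, and that its image contains all $\cP$-linear maps.

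By duality it suffices to consider $\Hom(V,\delta(U))$, which is computed from the $*$-restriction of $V$ to $\Gr_M$. The dimension estimate of \cite{MV} bounds compactly supported cohomology on any locally closed subset of a semi-infinite orbit. Apply it to the complement of $\Gr_M$, after a further constant term to the torus. It shows that the normalized restriction of $V$ is connective, and that $\CT(V)$ surjects onto its ${}^pH^0$. This gives the first two claims. For the third, we may assume that $U$ has a single degree. A $\cP$-linear map $V\to U$ factors through $\mathrm{ind}_{\cP}^{\cG}U$ and then through the component of top degree of this module. The semi-infinite orbit of top degree meets the support only in $\Gr_M$. So on that component $\CT$ is the $*$-restriction, and the map lifts.

Let $\mathcal B$ be the additive category of $\cP$-modules $V\otimes U$ with $V$ and $U$ tilting. We have constructed a functor $\mathcal B\to\mathcal K$, and it is coherent because the mapping spaces are discrete. It extends to $K^b(\mathcal B)$, and acyclic complexes give the zero functor.

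It remains to see that $\Perf(B\cP)$ is the quotient of $K^b(\mathcal B)$ by acyclic complexes, up to summands (compare \cite{AB}). Clearly $\mathcal B$ generates. The ring of functions on $\cG$ modulo the unipotent radical of $\cP$ has a good filtration. So $K^b(\mathcal B)$ is the subcategory generated by free modules in the derived category of $\cG\times\cM$-equivariant modules over this ring. In particular it contains the Koszul complexes in (K). Tensoring with them replaces any complex, up to an acyclic one, by a complex with terms $V\otimes U(-jk)$, where $j\ge1$, the modules $V,U$ are tilting, and $U$ lies in a fixed finite set. For large $k$, Kempf vanishing kills all higher $\Ext_{\cP}$ from these terms to the terms of any given complex. This gives full faithfulness.
\end{proof}

By (K), $\Eis_U(K)$ is built from Hecke translates of Eisenstein series supported on deep strata, whenever $K\in\N_M$ has finite type support. By Lemma \ref{deep}, it therefore lies in $\N$ and has finite type support, and it is compact if $K$ is.

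\section{The Whittaker functor applied to Eisenstein series}

Let $\kk=\Z$. Let $\D_P$ be the category of $\O_Z$-modules in $\Ind\Perf(B\cP)$, and let $\tau:Z/\cP\to\Loc$ be the projection. Let $Z_P$ be the derived fiber of the product of commutators $\cP^{2g}\to\cP$. Let $Z'_P$ be the derived fiber of the same map to the kernel of the block determinants. Write $\O'_P\in\D_P$ for the structure sheaf of $Z'_P$. Thus $\O_{Z_P}=\O'_P\otimes\bigwedge[\epsilon_1,\dots,\epsilon_r]$. Define $\O'_M$ and $R_M$ as for $G$; again $R_M$ is a normal domain. Put $W'_M=\O'_M*W_M$ and $\sE(U)=\Eis_U(W'_M)$.

\begin{theorem}\label{eis}
For $U\in\Perf(B\cP)$ we have $\Psi\sE(U)\simeq\tau_*(\O'_P\otimes U)$.
\end{theorem}

The functor $U\mapsto\Psi\sE(U)$ is $\Perf(B\cG)$-linear. By rigidity there is an object $\E\in\D_P$ with $\tau_*(\E\otimes U)=\Psi\sE(U)$. We must show that $\E\simeq\O'_P$. The ring $R_M=\End^0(W'_M)$ acts on $\E$. We call this the \emph{source action}.

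Fix a strictly dominant central cocharacter of $\cM$, and use it to speak of weights. Say that $X\in\D_P$ is \emph{nonnegative} if $\Hom(U\otimes\O,X)=0$ for all $\cM$-modules $U$ of negative weight. The $\cP$-module $(\g/\p)^*$ has negative weights. We obtain $\O_{Z_P}$ from $\O$ in two steps:
\begin{equation}\label{tate}
\O^+=\O\otimes_{\O_Y}\O_{\cP^{2g}},\qquad \O_{Z_P}=\O^+\otimes_{\bigwedge((\g/\p)^*[1])}\Z .
\end{equation}
The Koszul and Tate resolutions for these steps show that the cone of $\O\to\O_{Z_P}$ is a colimit of shifts of objects $U\otimes\O$ of negative weight. So $\Hom(\O_{Z_P},X)=\Hom(\O,X)$ for nonnegative $X$. Killing the $\epsilon_i$ attaches cells in degrees $\le-2$. Hence
\begin{equation}\label{proj}
\Hom^0(\O'_P,X)=\Hom^0(\O,X)
\end{equation}
if $X$ is nonnegative and $\Hom(\O,X)$ lies in degree $0$. This applies to $X=\O'_P$, and gives $\End^0(\O'_P)=R_M$. We call the resulting action the \emph{target action}.

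\begin{lemma}\label{first}
The object $\E$ is nonnegative, and $\Hom(\O,\E)$ is free of rank one for the source action, in degree $0$. The underlying complex of $\E$ is connective, and a generator of $\Hom(\O,\E)$ generates its sheaf $H^0$.
\end{lemma}

\begin{proof}
We have $\Hom(U\otimes V(-k)\otimes\O,\E)=\Hom(V*W,\sE(U^*(k)))$. If $U$ has negative weight, $k$ is large and $V$ has weights $\le k\lambda$, this vanishes by Proposition \ref{top}(a). So $\E$ is nonnegative by (K). The kernel of $T_k(-k)\to\Z$ has negative weights. Hence for large $k$, Proposition \ref{top}(b) and Theorem \ref{ff} give
$$\Hom(\O,\E)=\Hom(T_k*W,\sE(\lambda^k))=\Hom(W_M,W'_M)=R_M .$$
The object $\sE(\lambda^k)$ is connective. By Proposition \ref{top}(c), the generator $T_k*W\to\sE(\lambda^k)$ has connective fiber. By Proposition \ref{exact}, the underlying complex of $\tau_*\E(k)$ is connective, with $H^0$ generated by $T_k$. This holds for all large $k$, and $\lambda$ is ample on $\cG/\cP$. The last assertion follows.
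\end{proof}

\begin{lemma}\label{second}
The group $H=\Hom^0(\E,\O'_P)$ is free of rank one for the source action. It is identified with $\Hom^{\gamma d-r}(\sE(\lambda^\gamma),W)$.
\end{lemma}

\begin{proof}
Let $\mathbb D$ be the internal Hom into $\O$ in $\D_P$. The object $\O'_P$ is reflexive, and computing canonical bundles gives
$$\mathbb D\O'_P=\O'_P(2g-1)[r-(2g-1)d].$$
So $\Hom(\E,\O'_P)=\Hom(\O'_P,X)$, where $X=(\mathbb D\E)(1-2g)[(2g-1)d-r]$. The canonical bundle of $\cG/\cP$ is $\lambda^{-1}$. By Serre duality for $\tau$ and Theorem \ref{ff},
$$\Hom(U\otimes\O,X)=\Hom(\sE(U(\gamma)),W)[\gamma d-r].$$
Replace $U$ by $U\otimes V(-k)$, where $U$ is an $\cM$-module and $k$ is large. By Lemma \ref{deep} the right side becomes
\begin{equation}\label{dual}
\Hom\big(U(\gamma-k)*W'_M,\ \res^-(V^**W)\big)[-r].
\end{equation}

We apply Proposition \ref{top} to the opposite parabolic, which is conjugate to the standard one with the blocks reversed. Its character is $\lambda^{-1}$. In its Whittaker sheaf the $j$-th block is twisted by $\Omega^{n-a_j}$ instead of $\Omega^{a_{j-1}}$. This sheaf differs from $W_M(\gamma)$ by a translation by line bundles of degree zero. Nilpotent sheaves are locally constant along such translations, so the two are isomorphic.

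If $U$ has negative weight and $V$ has weights $\le k\lambda$, then \eqref{dual} vanishes by part (a). So $X$ is nonnegative by (K). If $U$ is trivial and $V=T_k$, then by part (b) the complex \eqref{dual} is
$$\Hom(W'_M,W_M)[-r]=\Hom(\O'_M,\O_M)[-r]=R_M.$$
Thus $\Hom(\O,X)=R_M$, and \eqref{proj} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eis}]
We may assume that $P$ is proper. By \eqref{proj} the generator in Lemma \ref{first} extends to a map $\varphi:\O'_P\to\E$. We show that $\varphi$ has a retraction, and then that $\E$ has no other summand.

\emph{Step 1.} For $b\in R_M$ acting on $\O'_P$, write $\varphi b=\alpha(b)\varphi$, where $\alpha(b)$ acts by the source action. Then $\alpha$ is a ring endomorphism of $R_M$. By Propositions \ref{top}(c) and \ref{exact}, every map $T_k*W\to\sE(\lambda^k)$ factors through the generator, so its image under $\Psi$ factors through $\tau_*\varphi(k)$. Since $\Hom^0(T_k\otimes\O,\tau_*\O'_P(k))=R_M$, the map $\alpha$ is surjective. As $R_M$ is Noetherian, $\alpha$ is an automorphism.

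Let $h\in R$ be the discriminant of the characteristic polynomial of the first standard generator of $\pi_1(C)$. Its restriction $\bar h\in R_M$ is nonzero. For large $k$ we have $\End^0(\sE(\lambda^k))=R_M$. So $h$ acts on $\sE(\lambda^k)$ through the source action, necessarily by $\alpha(\bar h)$. By (K), $h-\alpha(\bar h)$ is nilpotent on $\sE(\lambda^\gamma)$. By Lemma \ref{second} it follows that $h$ acts on $H$ as $\alpha(\bar h)$. In particular $h$ is injective on $H$.

\emph{Step 2.} For $i=1,2$, let $h_i\in R_M$ be the product, over pairs of distinct blocks, of the resultants of the characteristic polynomials of the $i$-th generator of $\pi_1(C)$. Put $J=(h_1,h_2)$. Then $h_1$ divides $\bar h$. Twisting the second generator by scalars on the blocks preserves each component of $h_1=0$ and makes $h_2$ nonzero. So $J$ has height at least $2$. Outside the zero set of $J$ there are no nonzero maps between distinct blocks, so the groups $H^2(C,-)$ of the off-diagonal blocks vanish. There $Z'_P$ is smooth over the integral scheme $Z'_M$.

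For $b\in R_M$, let $X_b$ be the cone of $b$ on $\O'_P$ if $b\neq0$, and let $X_0=\O'_P$. We have shown that the bounded coherent complex $\tau^{<0}X_b$ is killed by a power of $J$. Suppose that $\psi\in H$ satisfies $\psi\varphi\in bR_M$. The composite $\E\to X_b\to H^0(X_b)$ kills the generator, so it is zero by Lemma \ref{first}. Hence $\E\to X_b$ factors through $\tau^{<0}X_b$. For the target action this gives
\begin{equation}\label{sat}
\psi\varphi\in bR_M\quad\Longrightarrow\quad J^s\psi\subset bH\ \text{ for some }s.
\end{equation}

\emph{Step 3.} Take $b=0$ in \eqref{sat}. By Step 1, the map $\psi\mapsto\psi\varphi$ is injective. So it identifies $H$, with its target action, with a nonzero ideal $\mathfrak a\subset R_M$. The source action is by endomorphisms of $\mathfrak a$. Since $R_M$ is normal, these are multiplications by elements of $R_M$. Let $\psi$ generate $H$ for the source action and put $b=\psi\varphi$. Then $\mathfrak a=bR_M$. Now \eqref{sat} gives $J^sb\subset b^2R_M$, that is, $J^s\subset bR_M$. As $J$ has height at least $2$, $b$ is a unit. So $\E=\O'_P\oplus\mathcal C$ for some $\mathcal C$.

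\emph{Step 4.} Let $U$ be a tilting $\cM$-module and let $k$ be large. By Theorem \ref{ff},
$$\End^0(\tau_*(\E\otimes U(k)))=\End^0(\sE(U(k)))=\End^0(U\otimes\O'_M).$$
This ring is torsion-free. For trivial $U$ it is the domain $R_M$, so $\tau_*\mathcal C(k)=0$ for all large $k$. By ampleness $\mathcal C\otimes\Q=0$. So for every $U$ the idempotent of the summand $\tau_*(\mathcal C\otimes U(k))$ is torsion, hence zero. By (K), $\tau_*(\mathcal C\otimes U)=0$ for all $U\in\Perf(B\cP)$. Therefore $\mathcal C=0$.
\end{proof}

\section{Induction on the Levi subgroup}

\begin{lemma}\label{support}
Let $F\in\N$ be supported on finitely many components. Suppose that for every proper $P$ and every compact $K\in\N_M$ we have $\Hom(\Eis(\eta*K),F)=0$ whenever all gaps of the character $\eta$ of $\cM$ are sufficiently negative. Then $F$ has finite type support.
\end{lemma}

\begin{proof}
Otherwise $F$ has nonzero stalks at a sequence of bundles of fixed degree whose Harder-Narasimhan polygons are unbounded. Pass to a subsequence in which each gap between consecutive slopes is either bounded or tends to infinity. The unbounded gaps define a proper parabolic, which we regard as opposite to a standard $P$. Passing to a further subsequence, the bundles lie in its deep strata over translates $\U_\eta$ of a fixed admissible $\U\subset\Bun_M$, with all gaps of $\eta$ tending to $-\infty$. Take for $K$ a compact generator of $\N_M(\U)$. By Lemma \ref{deep}, $F$ vanishes on these strata from some point on. This is a contradiction.
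\end{proof}

\begin{proposition}\label{generate}
The compact objects $\Eis(U*W_M)$ generate $\N$, where $P$ runs over all standard parabolics, including $G$, and $U$ runs over $\cM$-modules. If $K\in\N$ is compact, then $\Psi K\in\Coh_{\Nilp}(\Loc)$.
\end{proposition}

\begin{proof}
We use induction on $n$. Let $F$ be right orthogonal to these objects; we may assume that it lives on one component. By induction and transitivity of Eisenstein series, $F$ is right orthogonal to $\Eis(K)$ for every proper $P$ and every $K\in\N_M$. So $F$ has finite type support by Lemma \ref{support}. The case $P=G$ gives $\Psi F=0$. Then $\End(F)=0$ by Corollary \ref{orth}, and so $F=0$.

Since $W_M$ is built from $W'_M$, every compact $K$ is built from the objects $\sE(U)$. So $\Psi K$ is coherent by Theorem \ref{eis}. Now extend scalars to a field. The object $K$ is built from projectives, so $\End(\Psi K)=\End(K)$ is bounded above. Hence the coefficients of the characteristic polynomial of $\xi$, which have positive cohomological degree, act nilpotently on $\Psi K$. So its singular support is nilpotent.
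\end{proof}

\begin{lemma}\label{finite}
Let $\kk$ be a field and let $\F',\F$ be coherent on $\Loc$. Each $\Hom^i(\F',\F)$ is finitely generated over $\O(Y)^{\cG}$. If $\F$ has nilpotent singular support, then $\Hom(\F',\F)$ is bounded.
\end{lemma}

\begin{proof}
The algebra $B=\O(Y)\otimes\Sym(\g[-2])$ has a good filtration, and $\Ext^*_Z(\F',\F)$ is a finitely generated $B$-module. By \cite[Theorem 1.1]{SvdK} its $\cG$-cohomology vanishes in large degrees and is finitely generated over $B^{\cG}$. This gives the first assertion.

Let $\xi$ be nilpotent and commute with $y$. Then $y$ preserves the kernels of the powers of $\xi$, so the closure of the orbit of $(y,\xi)$ contains a point $(y',0)$. Hence invariants of positive degree vanish on the singular support of $\F$. So they act nilpotently, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{ff} and Proposition \ref{generate}, $\Psi$ embeds the compact objects fully faithfully in $\Coh_{\Nilp}(\Loc)$. Let $\F\in\Coh_{\Nilp}(\Loc)$. Define $F\in\N$ by
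$$\Hom(K,F)=\Hom(\Psi K,\F)\qquad\text{for compact }K.$$
Taking $K=T*W$ gives $\Psi F=\F$. We must show that $F$ is compact. Suppose first that $\kk$ is a field.

\emph{The support of $F$ has finite type.} The center of $\cG$ acts on $\F$ with finitely many weights, so $F$ lives on finitely many components. We check the hypothesis of Lemma \ref{support} for a parabolic $P$ with Levi $M$. Apply Proposition \ref{generate} to $M$ and then use Theorem \ref{eis}. This reduces us to showing that
$$\Hom(\tau_*(\O'_{P_1}\otimes U\otimes\eta),\F)=0$$
for a fixed parabolic $P_1\subset P$, a fixed module $U$ for its dual Levi, and characters $\eta$ of $\cM$ with very negative gaps.

Take weights with respect to a strictly dominant central cocharacter of $\cM$. The weights of $\O(\cP_1)$ and of $\g/\p_1$ are nonnegative. In the notation of \eqref{tate} for $P_1$, the non-equivariant $\Hom_Z(\O^+,\F)$ is coherent on $\cP_1^{2g}$, so its weights are bounded below. Passing to $\O'_{P_1}$ adds symmetric powers of $\g/\p_1$ and variables of weight zero, which preserves the bound. The cohomology of the unipotent radical of $\cP_1$ does not lower weights either. For the central character to match, the total degree of $\eta$ must be bounded, so its weight tends to $-\infty$. After twisting by $\eta^{-1}$, by $U^*$ and by the canonical bundle of $\cG/\cP_1$, all weights are positive. So the equivariant Hom vanishes.

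\emph{The object $F$ is compact.} Let $\U$ be an admissible open substack containing the support of $F$. Let $\Pi$ be a compact projective generator of $\N(\U)$. Then $\N(\U)$ is the category of modules over the connective algebra $\End(\Pi)=\End(\Psi\Pi)$. By Lemma \ref{finite}, the cohomology groups of this algebra are finitely generated over a central Noetherian ring. By the same lemma, the module $\Hom(\Pi,F)=\Hom(\Psi\Pi,\F)$ is bounded with finitely generated cohomology. So $F$ is bounded, and it has a resolution by finitely many copies of $\Pi$ in each degree. It is compact provided that $\Hom(F,F')$ is bounded above uniformly over perverse $F'\in\N(\U)$.

By Theorem \ref{ff} and Lemma \ref{finite}, $\End(F)=\End(\F)$ is bounded. So the Chern classes of the fiber $E_x$ act nilpotently on $F$. Let $e$ be the frame bundle of $E_x$ over $\U$. Up to a shift, $e_!e^!F$ is the iterated cone of these Chern classes on $F$. Hence $F$ is built from $e_!e^!F$, and it suffices to bound $\Hom(e^!F,e^!F')$. Adding a higher level structure at $x$ is a torsor for a unipotent group, so it does not change this complex. It turns the frame bundle into a scheme of finite type, whose dimension gives the uniform bound. This proves the theorem over a field.

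Finally let $\kk=\Z$. Extend $\Psi$ from compact objects to a continuous fully faithful functor $\N\to\Ind\Coh(\Loc)$. The object $F$ is the value of its right adjoint on $\F$. The formation of $F$ commutes with tensoring with $\Q$ and with each $\mathbb F_\ell$. By the case of fields, the counit becomes an isomorphism after each of these operations, so it is an isomorphism. Thus the image of $F$ is the compact object $\F$. By full faithfulness $F$ is compact.
\end{proof}

\end{document}
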